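\documentclass{siamltex}
\usepackage{amsfonts,amsmath,amssymb}

\def\eps{\varepsilon}
\def\C{\mathbb C}
\def\iu{\mathrm{i}}
\def\e{\mathrm{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{remark}[theorem]{Remark}

\title{Structured eigenvalue optimization and the optimal rate of approximate diagonalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conditioning of eigenvectors that can be achieved by perturbing an arbitrary matrix is determined up to a subpolynomial factor in the dimension. It is shown that every complex $n\times n$ matrix of norm at most $1$ lies within distance $\delta$ of a matrix with eigenvector condition number at most $\delta^{-2}(n/\delta)^{o(1)}$. A truncated annihilation operator shows that this is optimal, up to a factor $n^{o(1)}$, for all $\delta\ge n^{-1/2}$. The perturbation is obtained from a short sequence of structured eigenvalue optimization problems. Testing their optimizers against low-rank matrices bounds the resolvent. Testing them against the structured projections of the spectral projectors shows that the number of eigenvalues in a family of thin strips falls superexponentially along the sequence.
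\end{abstract}

\pagestyle{myheadings}\thispagestyle{plain}
\markboth{}{Eigenvalue optimization and approximate diagonalization}

\section{Introduction}

We use eigenvalue optimization to study how well a matrix can be approximated by one with a well-conditioned basis of eigenvectors. For an invertible matrix $S$ let $\kappa(S)=\|S\|\,\|S^{-1}\|$, in the spectral norm. Let $\kappa_V(B)$ be the infimum of $\kappa(S)$ over all $S$ for which $SBS^{-1}$ is diagonal, with $\kappa_V(B)=\infty$ if there is none. The quantity of interest is
\[
K(n,\delta)=\sup_{A\in\C^{n,n},\ \|A\|\le1}\ \ \inf_{\|B-A\|\le\delta}\kappa_V(B).
\]
It governs the accuracy with which functions of a nonnormal matrix can be evaluated by diagonalizing a nearby matrix \cite{Dav}.

Davidson, Herrero and Salinas \cite{DHS} asked whether $K(n,\delta)$ is bounded in $n$; see also \cite[Problem 1.17]{DS}. Davies \cite{Dav} conjectured a bound of the form $c_n/\delta$. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved
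\begin{equation}\label{bkms}
K(n,\delta)\le 4n^{3/2}(1+1/\delta)
\end{equation}
by adding a Gaussian matrix, and they asked for the true dependence on $n$. Their lower bound has order $\delta^{-1+1/n}$ for fixed $n$ and $\delta\to0$. Later work treats real perturbations \cite{JSS}, eigenvalue gaps \cite{BGKS}, sparse perturbations \cite{SSZ} and deterministic algorithms \cite{Col}. All these upper bounds contain a positive power of $n$.

The goal of this article is to find the joint dependence on $n$ and $\delta$. We show that
\begin{equation}\label{law}
K(n,\delta)=\min\Bigl(\frac{\sqrt n}{\delta},\,\frac1{\delta^2}\Bigr)\,n^{o(1)}
\qquad\text{uniformly for } 2^{-n/2}\le\delta\le1 .
\end{equation}
The main result is the upper bound $\delta^{-2}n^{o(1)}$ in the range $\delta\ge n^{-1/2}$, which matches the lower bound there. The factor $n^{o(1)}$ is not removed, so we do not obtain a bound that is entirely free of $n$. The proof is not an efficient algorithm, since it uses global optimizers.

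Our starting point is an idea of Guglielmi, Lubich and Sicilia \cite{GLS}. The gradient of a simple eigenvalue is a rank-$1$ matrix. Hence optimality within a linear structure is expressed through the orthogonal projection of a rank-$1$ matrix onto that structure. In \cite{GLS} this is used to compute extremal perturbations. Here the functional involves all eigenvalues, and we turn the observation around: an optimizer cannot be improved in these directions, and this restricts its resolvent and the location of its eigenvalues.

Some other ingredients also come from earlier work. Logarithmic determinants are a standard tool in spectral regularization, see e.g.\ \cite{Sni}. We use the similarity and dilation theorems of Paulsen and Arveson \cite{Pau}, and the dyadic estimate for triangular truncation \cite{KP}. Making a correction in an ill-conditioned basis while keeping it small in the original basis is related to a perturbation argument of Bochi and Navas \cite{BN}.

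In Section~\ref{sec:problem} we state the results and introduce the functional. Section~\ref{sec:free} bounds the resolvent at an optimizer. In Section~\ref{sec:ref} we construct an adapted basis and prove a basic lemma on determinants. Section~\ref{sec:struct} studies the structured optimization problem that removes eigenvalues from the strips. Section~\ref{sec:flow} passes from empty strips to a diagonalization, and Section~\ref{sec:two} combines these steps. Section~\ref{sec:ex} contains the example for the lower bound and the case of small $\delta$.

\section{Problem description}\label{sec:problem}

\subsection{Statement of the results}
Throughout, $C$ and $c$ are positive absolute constants, and $a\lesssim b$ means $a\le Cb$.

\begin{theorem}[Upper bound]\label{thm:up}
Let $\|A\|\le1$, $0<\delta\le1$ and $\ell_*=3+\log(n/\delta)$. There is a matrix $B$ with $\|B-A\|\le\delta$ and
\[
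\kappa_V(B)\le\delta^{-2}\exp\bigl(C\,\ell_*^{1/2}(\log\ell_*)^{3/2}\bigr).
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:low}
For $n\ge2$ and $2^{-n/2}\le\delta\le1$,
\[
K(n,\delta)\ge\frac{c}{\log n}\,\min\Bigl(\frac{\sqrt n}{\delta},\,\frac1{\delta^2}\Bigr).
\]
\end{theorem}

For $\delta<n^{-1/2}$ a single optimization problem gives $K(n,\delta)\le9\sqrt n/\delta$; see Proposition~\ref{prop:small}. The three statements together prove \eqref{law}.

\subsection{The functional}
Until the end of Section~\ref{sec:two} we fix
\[
\ell=\lceil\log(n/\delta)\rceil+\ell_0,\qquad r=\delta/\ell,\qquad \eps=\e^{-10\ell}.
\]
Here $\ell_0$ is a sufficiently large absolute integer, on which the constants $C$ do not depend. Thus $n\le\e^\ell$ and $\e^{-2\ell}\le r\le1/10$. We write $\|\cdot\|_F$ and $\|\cdot\|_1$ for the Frobenius and the nuclear norm, and $\Re M=(M+M^*)/2$.

Let $t_j=(j+\frac12)r$ and $\cJ=\{j:|t_j|\le3\}$, so that $5/r\le|\cJ|\le7/r$. Let $\omega_s$ be normalized arclength on the union of the segments $\{t_j+s+\iu y:|y|\le3\}$, $j\in\cJ$. For $0<w\le r/4$ define the probability measures
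\[
\Lambda_w=\tfrac13(\omega_{-w}+\omega_0+\omega_w),\qquad
\nu_w=\tfrac12\Lambda_w+\frac1{4w}\int_{-w}^w\omega_s\,ds .
\]
The measure $\nu_w$ lives on the \emph{$w$-strips} $\{|\Re z-t_j|\le w,\ |\Im z|\le3\}$. There it has a constant area density $D\ge r/(168w)$. In addition it has a linear density at least $r/252$ on the segments that carry $\Lambda_w$.

If $\Re\zeta$ has distance at least $\e^{-4\ell}$ from every $t_j+s$, then
\begin{equation}\label{kernel}
\int\min\Bigl(\frac1{|z-\zeta|},\frac r{|z-\zeta|^2}\Bigr)\,d\omega_s(z)\lesssim r\ell .
\end{equation}
Indeed, $\omega_s$ has linear density $\lesssim r$. In arclength, each of the at most three segments within horizontal distance $r$ contributes $\lesssim\ell$, and a segment at horizontal distance $d\ge r$ contributes at most $\pi r/d$.

For the measure $\nu$ under consideration, our functional is
\[
\Phi(B)=\int\log|\det(z-B)|\,d\nu(z)=\sum_{i=1}^n\varphi(\lambda_i(B)),\qquad
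\varphi(\lambda)=\int\log|z-\lambda|\,d\nu(z).
\]
The function $\varphi$ is continuous and subharmonic, and it grows logarithmically.

We call $B$ \emph{$(w,\gamma)$-regular} if $\|B\|\le2$, if $B$ has no eigenvalue on the support of $\Lambda_w$, and if
\begin{equation}\label{gain}
\int\|U(z-B)^{-1}V\|_1\,d\Lambda_w(z)\le\gamma\,\|U\|_F\|V\|_F\qquad\text{for all }U,V\in\C^{n,n}.
\end{equation}
We denote by $m(B,w)$ the number of eigenvalues of $B$ in the $w$-strips, counted with algebraic multiplicity.

\section{Low-rank variations of an optimizer}\label{sec:free}

We begin with perturbations that are not subject to any structure. They are penalized by
\[
p_\sigma(E)=\sigma^{-2}\|E\|_F^2+\sigma^{-1}\tr(\eps^2I+E^*E)^{1/2}\ \ge\ \sigma^{-1}\|E\|_1 .
\]

\begin{theorem}[Resolvent at an optimizer]\label{thm:free}
Let $\nu=\nu_w$ and $\e^{-3\ell}\le\sigma\le r$. Let $B_\circ$ be any matrix, and let $E$ maximize $\Phi(B_\circ+E)-p_\sigma(E)$ over $\C^{n,n}$. Then $\|E\|\le\frac52\sigma$. The matrix $B=B_\circ+E$ has no eigenvalue on the support of $\Lambda_w$, and it satisfies \eqref{gain} with $\gamma\lesssim\ell^2/\sigma$.
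\end{theorem}

\begin{proof}
Write $R(z)=(z-B)^{-1}$. For $Y=Y_1Y_2$ with $Y_1\in\C^{n,j}$, $Y_2\in\C^{j,n}$, and for $\tau\in\C$, optimality gives
\begin{equation}\label{opt}
\int\log|\det(I_j-\tau Y_2R(z)Y_1)|\,d\nu(z)\le p_\sigma(E+\tau Y)-p_\sigma(E).
\end{equation}
The function $E\mapsto\tr(\eps^2I+E^*E)^{1/2}$ is the nuclear norm of $\binom{\eps I}{E}$. It is therefore $1$-Lipschitz in $\|\cdot\|_1$. It is also a concave function of $E^*E$, with derivative at most $I/(2\eps)$. We average \eqref{opt} over $|\tau|=1$. By Jensen's formula, the circular mean of the logarithmic modulus of a polynomial dominates the logarithmic moduli of its constant and its leading coefficient. Hence
\begin{equation}\label{jensen}
\int\log^+|\det(Y_2R(z)Y_1)|\,d\nu(z)\le\frac{\|Y\|_F^2}{\sigma^2}+\frac1\sigma\min\Bigl(\|Y\|_1,\frac{\|Y\|_F^2}{2\eps}\Bigr).
\end{equation}

(a) \emph{Norm of $E$.} Choose unit vectors with $x^*Ey=\|E\|$. In \eqref{opt} take $Y=xy^*$ and $\tau=-\sigma\e^{\iu\theta}$, and average over $\theta$ with the weight $1+\cos\theta$. The right-hand side is at most $2-2\|E\|\sigma^{-1}\cos\theta$, which has weighted mean $2-\|E\|/\sigma$. For any $a\in\C$, the function $\log|1+a\e^{\iu\theta}|$ has mean $\log^+|a|\ge0$, and its first Fourier coefficient has modulus $\frac12\min(|a|,1/|a|)\le\frac12$. So the left-hand side has weighted mean at least $-\frac12$. This gives $\|E\|\le\frac52\sigma$.

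(b) \emph{A crude bound.} Let $z_0$ lie in the support of $\Lambda_w$, not be an eigenvalue, and have $s=\|R(z_0)\|\ge1$. Choose unit vectors with $|y^*R(z_0)x|=s$. The Neumann series gives $|y^*R(z)x|\ge s/2$ for $|z-z_0|\le1/(3s)$. This disc has $\nu$-measure at least $r/(756s)$. With $Y=(2\e/s)xy^*$, \eqref{jensen} yields $r/(756s)\le4\e^2\e^{13\ell}/s^2$. Thus $\|R\|\le\e^{16\ell}$ at all such points, and consequently no eigenvalue lies on the support of $\Lambda_w$.

(c) \emph{The estimate \eqref{gain}.} Let $\|U\|_F=\|V\|_F=1$, and let $s_1(z)\ge s_2(z)\ge\dots$ be the singular values of $M(z)=UR(z)V$. Fix $j\le n$ and $t>0$. Let $G_1,G_2$ be independent $n\times j$ matrices with independent standard complex Gaussian entries. Put $Y_1=(t/j)VG_1$ and $Y_2=G_2^*U$. Then $\mathbb E\|Y\|_1\le t$ and $\mathbb E\|Y\|_F^2=t^2/j$.

We claim that
\[
\mathbb E\log|\det(G_2^*M(z)G_1)|\ge j\log s_j(z)+j(\log j-2).
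\]
By unitary invariance we may take $M(z)$ diagonal, with decreasing entries. Multiply the last $n-j$ rows of $G_1$ by a uniformly distributed phase. By subharmonicity, the expectation does not increase if these rows are replaced by zero. What remains is $\sum_{i\le j}\log s_i+2\,\mathbb E\log|\det G|$ for a $j\times j$ Gaussian matrix $G$. Now $|\det G|^2$ is a product of Gamma variables with parameters $1,\dots,j$. Their logarithms have means at least $\log i-1$, and the claim follows.

Taking expectations in \eqref{jensen}, we obtain
\[
\int\log^+\bigl(\e^{-2}t\,s_j(z)\bigr)\,d\Lambda_w(z)\le\frac2j\Bigl(\frac t\sigma+\frac{t^2}{j\sigma^2}\Bigr).
\]
For $t=j\sigma u$ with $0<u\le1$ the right-hand side is at most $4u$. Therefore $\Lambda_w\{s_j>s\}\le4\e^3/(j\sigma s)$ for every $s>0$. Since $s_j\le\e^{16\ell}$ by (b), integration gives $\int s_j\,d\Lambda_w\lesssim\ell/(j\sigma)$. Summing over $j\le n$ proves \eqref{gain}.
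\end{proof}

\section{A reference matrix with empty strips}\label{sec:ref}

In this section and the next, $B$ is $(w,\gamma)$-regular with
\begin{equation}\label{range}
\e^{-2\ell}\le w\le r/4,\qquad 1/r\le\gamma\le\e^{2\ell},
\end{equation}
and $m=m(B,w)$. Let $P^+$ and $P^-$ be the spectral projectors of $B$ for the eigenvalues in the right and the left halves of the $w$-strips. Define
\[
B^\flat=B+w(P^+-P^-),\qquad R^\flat(z)=(z-B^\flat)^{-1}.
\]
The matrix $B^\flat$ may be far from $B$ in norm. It serves only for comparison.

\subsection{An adapted basis}
We use the following combination of theorems of Paulsen and Arveson \cite[Theorem 9.1 and Corollary 7.7]{Pau}. Let $\Omega$ be compact, let $\mathcal A\subset C(\Omega)$ be a unital subalgebra, and let $u:\mathcal A\to\C^{n,n}$ be a completely bounded unital homomorphism. Then there are a positive definite $S$ with $\kappa(S)\le\|u\|_{cb}$, an isometry $J$ from $\C^n$ into a Hilbert space, and a unital $*$-representation $\pi$ of $C(\Omega)$ on that space, such that
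\begin{equation}\label{dil}
Su(g)S^{-1}=J^*\pi(g)J\qquad(g\in\mathcal A).
\end{equation}
If $u(g)=\int g(\zeta)T(\zeta)\,d\mu(\zeta)$, then
\begin{equation}\label{cb}
\|u\|_{cb}\le\sup_{\|U\|_F=\|V\|_F=1}\int\|UT(\zeta)V\|_1\,d|\mu|(\zeta).
\end{equation}
To see this, identify unit vectors of $\C^k\otimes\C^n$ with $n\times k$ matrices $\xi,\eta$. For a $k\times k$ contraction $g$, the corresponding matrix element of $g\otimes T$ is $\tr(\eta^*T\xi g^\top)$, which has modulus at most $\|\eta^*T\xi\|_1$. Polar decomposition reduces $\xi$ and $\eta$ to square matrices.

\begin{lemma}[Adapted basis]\label{lem:frame}
There are a positive definite $S$ with $\kappa(S)\lesssim\gamma/r$, an isometry $J$, and a bounded normal operator $N$, with the following properties.
\begin{itemize}
\item[\rm(a)] The spectrum of $\Re N$ has distance at least $w$ from all $t_j$, $j\in\cJ$, and $SR^\flat(z)S^{-1}=J^*(z-N)^{-1}J$ on the $w/2$-strips.
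\item[\rm(b)] $Z=B-B^\flat$ has rank $m$, and $\|SZS^{-1}\|\le w$.
\item[\rm(c)] For $|s|\le w/2$ we have $\int\|UR^\flat V\|_1\,d\omega_s\lesssim\ell\gamma\,\|U\|_F\|V\|_F$.
\item[\rm(d)] If $m=0$, then $M=SBS^{-1}$ commutes with orthogonal projections $Q_j$ that sum to $I$, and $\|\Re M-\sum_j jr\,Q_j\|\le r/2-w$.
\end{itemize}
\end{lemma}

\begin{proof}
The vertical lines through $t_j-w$, $t_j$, $t_j+w$, $j\in\cJ$, cut the band $|\Im z|\le4$ into pieces. Let $\Omega$ be the disjoint union of the closures of the bounded pieces. Let $\mathcal A$ consist of the continuous functions on $\Omega$ that are holomorphic in the interior. Let $u$ be the Riesz functional calculus of $B$, given by Cauchy integrals over the boundaries of these rectangles. With $R(\zeta)=(\zeta-B)^{-1}$ and $\|U\|_F=\|V\|_F=1$ we have
\begin{equation}\label{contour}
\int_{\partial\Omega}\|UR(\zeta)V\|_1\,|d\zeta|\lesssim\gamma/r .
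\end{equation}
This follows from \eqref{gain} where $|\Im\zeta|\le3$, and from $\|R(\zeta)\|\le1$ elsewhere. So \eqref{dil} holds with $\kappa(S)\lesssim\gamma/r$.

Let $f(\zeta)=\zeta\pm w$ on the rectangles adjacent to a line $\Re\zeta=t_j$, with the sign pointing away from that line. Let $f(\zeta)=\zeta$ on the other rectangles. Then $u(f)=B^\flat$. With $N=\pi(f)$, (a) and (b) follow from \eqref{dil}. For (d), let $\chi_j$ be the indicator of the rectangles between $t_{j-1}$ and $t_j$. Then $Q_j=Su(\chi_j)S^{-1}=J^*\pi(\chi_j)J$ is a Hermitian idempotent, and $|\Re f-jr|\le r/2-w$ where $\chi_j=1$.

It remains to prove (c). Let $\Omega_k$ be the union of the two rectangles adjacent to $t_k$, and let $P_k$ be the corresponding spectral projector of $B$. Let $z$ lie on the $j$th segment of $\omega_s$ and not be an eigenvalue of $B$. Then
\[
R^\flat(z)=R(z)(I-P_j)+R^\flat(z)P_j+\sum_{k\ne j}\bigl(R^\flat(z)-R(z)\bigr)P_k .
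\]
The first term equals $(2\pi\iu)^{-1}\oint(\zeta-z)^{-1}R(\zeta)\,d\zeta$, taken over the outer boundary of $\Omega_j$. The second is the Cauchy integral of $(z-f(\zeta))^{-1}R(\zeta)$ over the two rectangles of $\Omega_j$. In both cases the denominator has modulus at least $\max(w/2,|\Im(z-\zeta)|)$. For fixed $\zeta$, the $\omega_s$-integral of the modulus of the kernel over the $j$th segment is therefore $\lesssim r\ell$.

In the $k$th term of the sum the kernel is $(z-f(\zeta))^{-1}-(z-\zeta)^{-1}$. Here $|\Re(z-\zeta)|\ge5r/8$, so its modulus is $\lesssim w/|z-\zeta|^2$. For fixed $\zeta$, its $\omega_s$-integral over all segments $j\ne k$ is again $\lesssim r\ell$. Fubini's theorem and \eqref{contour} give (c).
\end{proof}

\subsection{A basic lemma}
From now on $\nu=\nu_{w'}$ with $w'=w/\ell^3$. Let
\[
\mathcal L(Y)=-\Re\int\tr\bigl(R^\flat(z)Y\bigr)\,d\nu(z),
\]
which is the derivative of $\Phi$ at $B^\flat$. The next lemma bounds the joint effect of two perturbations, one measured in the adapted basis and the other in the original basis. It is essential that the coefficient of $\|E\|_1$ contains no power of $r/w$.

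\begin{lemma}[Two perturbations]\label{lem:basic}
There is an absolute constant $C_1\ge1$ such that, for all $E$ and all $Y$ with $\|SYS^{-1}\|\le5r$,
\[
\Phi(B^\flat+Y+E)-\Phi(B^\flat)-\mathcal L(Y)\le C_1\ell\Bigl(\frac rw\,\|SYS^{-1}\|_F^2+\gamma\,\|E\|_1\Bigr).
\]
\end{lemma}

\begin{proof}
Scale $S$ so that $\|S\|=\|S^{-1}\|$. Write $E=E_1E_2$ with $\|E_i\|_F^2=\|E\|_1$, and put $\widetilde Y=JSYS^{-1}J^*$. For $z$ in the support of $\nu$ we factor $(z-N)^{-1}=\Theta\Delta$ into commuting functions of $N$, where
\[
\Theta=\max\bigl(|z-N|^{-1/2},r^{-1/2}\bigr),\qquad
\Delta^*\Delta=\Delta\Delta^*=\min\bigl(|z-N|^{-1},r|z-N|^{-2}\bigr).
\]
By Lemma~\ref{lem:frame}(a) and \eqref{kernel},
\begin{equation}\label{sq}
\|\Theta\|^2\le2/w,\qquad \Bigl\|\int\Delta^*\Delta\,d\nu\Bigr\|\lesssim r\ell .
\end{equation}
Define
\[
M=\Theta\widetilde Y\Delta,\quad T=\Theta\widetilde Y\Theta,\quad a=\Delta JSE_1,\quad b=E_2S^{-1}J^*\Delta,\quad h=E_2R^\flat E_1 .
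\]
All these operators have finite rank, so the determinants below can be taken in a finite-dimensional space. Taking a Schur complement, and using continuity if $I-M$ is singular, we find
\[
\det\bigl(I-R^\flat(Y+E)\bigr)=\det\begin{pmatrix}I-M&-Ta\\-b&I-h\end{pmatrix}.
\]
Fischer's inequality for the Gram matrix of the two block columns bounds the squared modulus of this determinant by $d_1d_2$, where
\[
d_1=\det\bigl((I-M)^*(I-M)+b^*b\bigr),\qquad
d_2=\det\bigl((I-h)^*(I-h)+a^*T^*Ta\bigr).
\]
Since $\tr M=\tr(R^\flat Y)$, the inequality $\log x\le x-1$ gives
\[
\log d_1\le-2\Re\tr(R^\flat Y)+\|M\|_F^2+\|b\|_F^2 .
\]

To estimate $d_2$, write $\Theta=r^{-1/2}I+\Theta_1$, where $0\le\Theta_1$ and $\Theta_1^2\le\Delta^*\Delta$. Then
\[
T=r^{-1}\widetilde Y+T_1,\qquad T_1=\Theta_1\widetilde Y\Theta+r^{-1/2}\widetilde Y\Theta_1,\qquad\|r^{-1}\widetilde Y\|\le5 .
\]
The matrix in $d_2$ is thus at most
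\[
I+h^*h+|h+h^*|+50\,a^*a+2a^*T_1^*T_1a .
\]
For positive semidefinite $P,Q$, both $\det(I+P+Q)$ and $\det(I+PQ)$ are at most $\det(I+P)\det(I+Q)$. Also $\log(1+s^2)\le s$ for $s\ge0$. Hence
\[
\log d_2\le3\|h\|_1+51\|a\|_F^2+2\|T_1\|_F^2 .
\]

We now integrate. By \eqref{sq},
\begin{align*}
\int\bigl(\|M\|_F^2+\|T_1\|_F^2\bigr)d\nu&\lesssim\frac1w\int\bigl(\|\Delta\widetilde Y\|_F^2+\|\widetilde Y\Delta\|_F^2\bigr)d\nu\lesssim\frac{r\ell}w\|\widetilde Y\|_F^2,\\
\int\bigl(\|a\|_F^2+\|b\|_F^2\bigr)d\nu&\lesssim r\ell\,\kappa(S)\|E\|_1\lesssim\ell\gamma\|E\|_1 .
\end{align*}
Finally, $\int\|h\|_1\,d\nu\lesssim\ell\gamma\|E\|_1$ by Lemma~\ref{lem:frame}(c).
\end{proof}

\section{A structured eigenvalue optimization problem}\label{sec:struct}

\subsection{Statement of the contraction result}

\begin{theorem}[Removing eigenvalues from the strips]\label{thm:step}
Let $B$ be $(w,\gamma)$-regular with \eqref{range}, $\|B\|\le2-5r$ and $m=m(B,w)\ge1$. Then there is a $(w/\ell^3,\ell^4\gamma)$-regular matrix $B'$ with
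\[
\|B'-B\|\le5r,\qquad m(B',w/\ell^3)\lesssim(w/r)^2\,m .
\]
\end{theorem}

\subsection{The structure and the optimizer}
Let $\Pi_1,\dots,\Pi_q$ be the spectral projections of $S$ for the dyadic intervals that meet its spectrum. Since $\kappa(S)\le\e^{5\ell}$, we have $q\lesssim\ell$. Our structure space and the orthogonal projection onto it are
\[
\cS=\{X:X\Pi_a=\Pi_aX\text{ for all }a\},\qquad\Pi^\cS(Y)=\sum_a\Pi_aY\Pi_a .
\]
For $X\in\cS$ we have $\|SXS^{-1}\|\le2\|X\|$ and $\|SXS^{-1}\|_F\le2\|X\|_F$. Put
\[
W=16C_1\ell\,r/w,\qquad\sigma^{-1}=C_1\ell\gamma,\qquad
p(X)=W\bigl(\|X\|_F^2+r^2\tr(X^*X/r^2)^\ell\bigr).
\]
Let $(X,E)$ maximize
\[
\Psi(X,E)=\Phi(B+X+E)-\mathcal L(X)-p(X)-p_\sigma(E)
\]
over $X\in\cS$ with $\|X\|\le2r$ and $E\in\C^{n,n}$. A maximizer exists by continuity and the quadratic growth of $p_\sigma$. We set $B'=B+X+E$.

\begin{lemma}[Size of the optimizer]\label{lem:size}
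We have $p(X)\lesssim\ell rw\,m$ and $\|X\|<2r$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:basic} with $Y=Z+X$. By Lemma~\ref{lem:frame}(b) we have $\|SYS^{-1}\|\le5r$ and $\|SYS^{-1}\|_F^2\le2mw^2+8\|X\|_F^2$. By the choice of $W$ and $\sigma$,
\begin{equation}\label{upper}
\Psi(X,E)\le\Phi(B^\flat)+\mathcal L(Z)+2C_1\ell rw\,m-\tfrac12p(X).
\end{equation}
On the other hand, $\Psi(X,E)\ge\Psi(0,0)=\Phi(B)-n\eps/\sigma\ge\Phi(B)-rw$.

Let $\lambda$ run through the $m$ eigenvalues of $B$ in the $w$-strips, and let $\lambda^\flat=\lambda\pm w$ be the corresponding eigenvalues of $B^\flat$. With $v=(\lambda-\lambda^\flat)/(z-\lambda^\flat)$,
\[
\Phi(B)-\Phi(B^\flat)-\mathcal L(Z)=\sum_\lambda\int\bigl(\log|1-v|+\Re v\bigr)\,d\nu(z).
\]
Where $|v|\le\frac12$, the integrand is at least $-|v|^2$. Moreover $\int|v|^2d\nu\lesssim rw\ell$, by \eqref{kernel} and $|z-\lambda^\flat|\ge w/2$. Where $|v|>\frac12$, we have $|z-\lambda^\flat|<2w$ and $|v|\le2$, so the integrand is at least $\log(|\Im(z-\lambda)|/2w)-2$. This region meets at most two segments of each $\omega_s$ and contributes at least $-Crw$.

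Hence $\Phi(B)\ge\Phi(B^\flat)+\mathcal L(Z)-C\ell rw\,m$. Comparison with \eqref{upper} bounds $p(X)$. It follows that $\tr(X^*X/r^2)^\ell\lesssim n$, and so $\|X\|\le r(C\e^\ell)^{1/(2\ell)}<2r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}
For the optimal $X$, the matrix $E$ is an optimizer of the kind considered in Theorem~\ref{thm:free}. Thus $\|B'-B\|\le2r+\frac52\sigma\le5r$, and $B'$ is $(w',\ell^4\gamma)$-regular. It remains to bound $m'=m(B',w')$.

\subsubsection*{The second variation}
Let $\lambda$ run through the distinct eigenvalues of $B'$ in the $w'$-strips. Denote their algebraic multiplicities by $\mu_\lambda$ and their spectral projectors by $P_\lambda$.

Let $Y\in\cS$. For small $\tau\in\C$, the characteristic polynomial of $B'+\tau Y$ splits into factors that are holomorphic in $\tau$, one for each distinct eigenvalue of $B'$. Each factor contributes a subharmonic function of $\tau$ to $\Phi(B'+\tau Y)$.

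None of the $\lambda$ lies on the support of $\Lambda_{w'}$. So near $\lambda$ the function $\varphi(\zeta)-\frac\pi2D|\zeta-\lambda|^2$ is harmonic, where $D\gtrsim\ell^3r/w$ is the area density of $\nu$. The eigenvalues $\lambda_i(\tau)$ that emanate from $\lambda$ satisfy $\sum_i(\lambda_i(\tau)-\lambda)=\tau\tr(P_\lambda Y)+O(\tau^2)$. By the Cauchy--Schwarz inequality, the mean of $\Phi(B'+\tau Y)-\Phi(B')$ over $|\tau|=t$ is at least
\[
\frac{\pi D}2\,t^2\sum_\lambda\frac{|\tr(P_\lambda Y)|^2}{\mu_\lambda}+O(t^3).
\]

For Hermitian $H,H'$, expansion in an eigenbasis of $H$ shows that the second derivative of $\tr(H+tH')^{2\ell}$ at $t=0$ is at most $2\ell(2\ell-1)\tr(H^{2\ell-2}H'^2)$. We apply this to the Hermitian dilations of $X$ and $\e^{\iu\theta}Y$. With
\[
G=\ell^2\bigl((XX^*/r^2)^{\ell-1}+(X^*X/r^2)^{\ell-1}\bigr)\in\cS,
\]
the mean of $p(X+\tau Y)-p(X)$ over $|\tau|=t$ is at most
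\[
Wt^2\bigl(\|Y\|_F^2+\tr G(YY^*+Y^*Y)\bigr)+O(t^3).
\]
The linear term has mean zero, and $\|X\|<2r$. Optimality therefore implies
\begin{equation}\label{levi}
\frac{\pi D}2\sum_\lambda\frac{|\tr(P_\lambda Y)|^2}{\mu_\lambda}\le W\bigl(\|Y\|_F^2+\tr G(YY^*+Y^*Y)\bigr)\qquad(Y\in\cS).
\end{equation}

\subsubsection*{Two test directions}
Let $\Pi\in\cS$ be the spectral projection of $G$ for the eigenvalues greater than $1$, and let $\Pi^\perp=I-\Pi$. Consider
\[
Y_\lambda=\Pi^\perp\,\Pi^\cS(P_\lambda)\,\Pi^\perp .
\]
For a simple eigenvalue, $Y_\lambda^*$ is a compression of the structured gradient of \cite{GLS}. We have $\tr(P_\lambda Y_\lambda^*)=\|Y_\lambda\|_F^2$. Taking $Y=Y_\lambda^*$ in \eqref{levi} thus gives $\|Y_\lambda\|_F^2\le6W\mu_\lambda/(\pi D)$. The rank of $Y_\lambda$ is at most $q\mu_\lambda$, so
\[
|\tr(P_\lambda\Pi^\perp)|=|\tr Y_\lambda|\le\mu_\lambda\Bigl(\frac{6qW}{\pi D}\Bigr)^{1/2}\le\frac{\mu_\lambda}2,
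\]
because $qW/D\lesssim1/\ell$. Since $\tr P_\lambda=\mu_\lambda$, we conclude that $|\tr(P_\lambda\Pi)|\ge\mu_\lambda/2$ for every $\lambda$.

The single direction $\Pi$ therefore moves all these eigenvalues. Taking $Y=\Pi$ in \eqref{levi}, and using $\tr\Pi\le\tr G$, we get
\[
\frac{\pi D}8\,m'\le3W\tr G .
\]
From $s^{\ell-1}\le s+s^\ell$ we have $W\tr G\le2\ell^2p(X)/r^2$. Lemma~\ref{lem:size} now yields
\[
m'\lesssim\frac{\ell^3w\,m}{Dr}\lesssim\frac{w^2}{r^2}\,m .
\]
This proves the theorem. \hfill$\Box$

\section{From empty strips to a diagonalization}\label{sec:flow}

Once the strips are empty, we contract the Hermitian part of each diagonal block to a scalar. The motion is kept block triangular with respect to the singular subspaces of the current basis, so that the basis does not amplify it.

In this section the $Q_j$ are orthogonal projections that sum to $I$, and $H=\sum_jjr\,Q_j$. A matrix is called block diagonal if it commutes with all $Q_j$.

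\begin{theorem}[Reduction to normal form]\label{thm:flat}
Let $M_0=S_0BS_0^{-1}$ be block diagonal with $\|\Re M_0-H\|\le h_0=r/2-w$, where $0<w\le r/4$. Let $L\ge1$ be an integer such that
\[
K:=\kappa(S_0)\bigl(\e r/(2w)\bigr)^{2L}\le2^{2^L}.
\]
Then there is a matrix $\widehat B$ with $\|\widehat B-B\|\le4r$ and $\kappa_V(\widehat B)\le K$.
\end{theorem}

The proof rests on two lemmas.

\begin{lemma}[Triangular completion]\label{lem:tri}
Let $\kappa(S)\le2^{2^L}$, and let $Z$ be Hermitian with $\|Z\|\le1$. There is a skew-Hermitian $T$ with $\|T\|\le L$ and $\|S^{-1}(Z+T)S\|\le6$.
\end{lemma}

\begin{proof}
Write $S=PU$ with $U$ unitary, and scale so that the positive definite factor $P$ has spectrum in $[1,2^{2^L}]$. For $0\le a<2^L$ let $\Pi_a$ be its spectral projection for $[2^a,2^{a+1})$, with the last interval closed. Put
\[
T=\sum_{a,b}\operatorname{sign}(a-b)\,\Pi_aZ\Pi_b .
\]
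Group the pairs $a\ne b$ by the leading binary digit in which they differ. Each of the $L$ groups is a direct sum of matrices $\left(\begin{smallmatrix}0&-Z'^*\\Z'&0\end{smallmatrix}\right)$, where $Z'$ is a submatrix of $Z$. Hence $\|T\|\le L$.

The matrix $P^{-1}(Z+T)P$ is block lower triangular. Its block diagonal has norm at most $2$, and its $d$th block subdiagonal has norm at most $2^{2-d}$. These bounds sum to at most $6$.
\end{proof}

\begin{lemma}[Sylvester equation]\label{lem:syl}
Let $M$ be block diagonal with $\|\Re M-H\|\le h<r/2$. For any $T$, put $T_0=\sum_jQ_jTQ_j$. Then $MY-YM=T-T_0$ has a solution with
\[
\|Y\|\le2\|T\|\Bigl(\frac1{r-2h}+\frac{\log2}r\Bigr).
\]
\end{lemma}

\begin{proof}
Let $T_k=\sum_jQ_{j+k}TQ_j$. These are the Fourier coefficients of $\theta\mapsto\e^{\iu\theta H/r}T\e^{-\iu\theta H/r}$. So $\sum_k|y^*T_kx|^2\le\|T\|^2$ for all unit vectors $x,y$. By the Cauchy--Schwarz inequality,
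\[
\Bigl\|\sum_{k\ge1}\e^{-tkr}T_k\Bigr\|\le\e^{-tr}(1-\e^{-2tr})^{-1/2}\|T\| .
\]
The matrix $M-H$ commutes with $H$, and $\|\e^{t(M-H)}\|\le\e^{h|t|}$ for real $t$. With $T_+=\sum_{k\ge1}T_k$, the integral $Y_+=\int_0^\infty\e^{-tM}T_+\e^{tM}dt$ therefore converges and solves $MY_+-Y_+M=T_+$. Its norm is at most
\[
\|T\|\int_0^\infty\frac{\e^{-t(r-2h)}}{\sqrt{1-\e^{-2tr}}}\,dt\le\|T\|\Bigl(\frac1{r-2h}+\frac{\log2}r\Bigr),
\]
because $\int_0^\infty\bigl((1-\e^{-2tr})^{-1/2}-1\bigr)dt=(\log2)/r$. The part with $k\le-1$ is treated in the same way with time reversed.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:flat}}
Put
\[
\beta(h)=4L\Bigl(\frac1{r-2h}+\frac1r\Bigr),\qquad K(h)=\kappa(S_0)\exp\int_h^{h_0}\beta .
\]
Then $K(0)\le K$. Call $h\in[0,h_0]$ attainable if there are an invertible $S$ and a block diagonal $M$ with
\[
\|\Re M-H\|\le h,\qquad\kappa(S)\le K(h),\qquad\|S^{-1}MS-B\|\le7(h_0-h).
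\]
The value $h_0$ is attainable. With the normalization $\|S\|=1$, compactness shows that there is a smallest attainable $h$.

Suppose that $h>0$. Let $Z=-(\Re M-H)/h$. Take $T$ from Lemma~\ref{lem:tri}, and then $T_0$ and $Y$ from Lemma~\ref{lem:syl}. For small $\tau>0$ make the Euler step
\[
M_\tau=M+\tau(Z+T_0),\qquad S_\tau=(I+\tau Y)S .
\]
The matrix $M_\tau$ is block diagonal. Since $T_0$ is skew-Hermitian, $\|\Re M_\tau-H\|\le h-\tau$. Moreover,
\begin{align*}
S_\tau^{-1}M_\tau S_\tau&=S^{-1}MS+\tau S^{-1}(Z+T)S+O(\tau^2),\\
\kappa(S_\tau)&\le\kappa(S)\bigl(1+2\tau\|Y\|+O(\tau^2)\bigr).
\end{align*}
We have $\|S^{-1}(Z+T)S\|\le6<7$ and $2\|Y\|<\beta(h)$. So $h-\tau$ is attainable for small $\tau$, which is a contradiction.

Hence $h=0$. Then $\Re M=H$ commutes with $M$, so $M$ is normal, and $\widehat B=S^{-1}MS$ has the stated properties. \hfill$\Box$

\section{Two-level iteration and proof of Theorem~\ref{thm:up}}\label{sec:two}

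The inner level consists of the optimization problem of Section~\ref{sec:struct}. The outer level narrows the strips according to
\[
w_t=r\ell^{-3(t+1)},\qquad\gamma_t=\ell^{4t+3}/r,\qquad0\le t\le t_*:=\bigl\lceil(\ell/\log\ell)^{1/2}\bigr\rceil .
\]
For large $\ell_0$ these parameters satisfy \eqref{range}, and $(5t_*+7)r\le\delta$.

Theorem~\ref{thm:free} with $B_\circ=A$, $w=w_0$ and $\sigma=r$ gives a $(w_0,\gamma_0)$-regular matrix $B_0$ with $\|B_0-A\|\le3r$. Let $m_t=m(B_t,w_t)$. As long as $m_t\ge1$ and $t<t_*$, Theorem~\ref{thm:step} gives a $(w_{t+1},\gamma_{t+1})$-regular matrix $B_{t+1}$ with
\[
\|B_{t+1}-B_t\|\le5r,\qquad m_{t+1}\le C\ell^{-6(t+1)}m_t\le\ell^{-5(t+1)}m_t .
\]
Its norm hypothesis holds because $\|B_t\|\le1+(5t+3)r$. Since $m_0\le n\le\e^\ell$ and $\e^\ell\ell^{-5t_*^2/2}<1$, we reach $m_t=0$ for some $t\le t_*$.

By Lemma~\ref{lem:frame}(d), this $B_t$ has the form required in Theorem~\ref{thm:flat}, with $\kappa(S_0)\lesssim\gamma_t/r$. Take $L=\lceil\log_2(10\ell)\rceil$. Then
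\[
K\lesssim r^{-2}\ell^{4t_*+3}\bigl(\e\,\ell^{3(t_*+1)}\bigr)^{2L}\le\delta^{-2}\exp\bigl(C\ell^{1/2}(\log\ell)^{3/2}\bigr).
\]
For large $\ell_0$ this is at most $\e^{6\ell}\le2^{2^L}$. Theorem~\ref{thm:flat} therefore gives $\widehat B$ with $\kappa_V(\widehat B)\le K$ and $\|\widehat B-A\|\le(5t_*+7)r\le\delta$. As $\ell\le(\ell_0+1)\ell_*$ and $\ell_0$ is absolute, Theorem~\ref{thm:up} follows. \hfill$\Box$

\section{An extremal example and the range of small perturbations}\label{sec:ex}

\subsection{The truncated annihilation operator}
Let $e_0,\dots,e_{n-1}$ be the standard basis. Define $Ae_0=0$ and $Ae_k=\sqrt{k/n}\,e_{k-1}$ for $k\ge1$, so that $\|A\|\le1$. For small $z$, the approximate left null vector of $A-z$ stays near $e_{n-1}$. The approximate right null vector moves rapidly with $z$. A fixed perturbation can couple the two only weakly.

We use standard facts on the operator $ae_k=\sqrt k\,e_{k-1}$ on square-summable sequences \cite{CG}. For $\zeta\in\C$ the vectors $\psi_k(\zeta)=\exp(\zeta a^*-\bar\zeta a)e_k$, $k\ge0$, form an orthonormal basis. For finitely supported $u$ and $b$,
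\begin{equation}\label{fock}
\|(a-\zeta)u\|^2=\sum_kk\,|\psi_k(\zeta)^*u|^2,\qquad\int_\C|\psi_k(\zeta)^*b|^2\,d^2\zeta=\pi\|b\|^2 .
\end{equation}
The matrix $A$ is the restriction of $a/\sqrt n$ to the invariant subspace $\C^n$.

\subsubsection*{Proof of Theorem~\ref{thm:low}}
Let $B=A+E$ be diagonalizable with $\|E\|\le\delta$. Let $z$ be uniformly distributed in the disc $|z|\le\frac14$, and put $u=(B-z)^{-1}e_{n-1}$. Then $\|(A-z)u\|\le1+\delta\|u\|$.

Define $v$ by $v_{n-1}=1$ and $v_{k-1}=z\sqrt{n/k}\,v_k$, so that $v^\top(A-z)=-zv_0e_0^\top$. For $1\le i\le n-1$, the geometric mean of $n-1,\dots,n-i$ is at least $((n-1)!)^{1/(n-1)}\ge n/\e$. Hence $|v_{n-1-i}|\le2^{-i}$. From $v^\top(B-z)u=1$ we get
\begin{equation}\label{one}
1\le2^{-n}\|u\|+\sum_{i=0}^{n-1}2^{-i}|b_i^*u|,\qquad b_i=E^*e_{n-1-i},\quad\|b_i\|\le\delta .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{fock},
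\[
|b_i^*u|\le\rho_i(z)\,(1+2\delta\|u\|),\qquad\rho_i(z)^2=\sum_{k\ge0}\frac{|\psi_k(\sqrt n\,z)^*b_i|^2}{\delta^2+k/n}.
\]
We use the integral in \eqref{fock} for $k<n$ and Parseval's identity for $k\ge n$. This gives
\[
\mathbb E\rho_i^2\le16\delta^2\sum_{k<n}\frac1{n\delta^2+k}+\delta^2\lesssim\frac1n+\delta^2\log n .
\]
So with probability at least $\frac23$,
\[
\sum_i2^{-i}\rho_i\le\rho:=C\bigl(n^{-1/2}+\delta\sqrt{\log n}\bigr),
\]
where we take $C\ge1$.

If $\rho>\frac12$, then either $n$ is bounded or $\delta^2\log n\gtrsim1$. The asserted lower bound is then at most $1$ for small $c$, because $\delta\ge2^{-n/2}$. We may thus assume $\rho\le\frac12$. Since $2^{-n}\le\delta\rho$, \eqref{one} shows that
\begin{equation}\label{ulow}
\|u\|\ge\frac1{6\delta\rho}\qquad\text{with probability at least }\tfrac23 .
\end{equation}

Now let $SBS^{-1}=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. Then $\|u\|^2\le\kappa(S)^2\sum_i\alpha_i|z-\lambda_i|^{-2}$, with weights $\alpha_i\ge0$ that sum to $1$ and do not depend on $z$. The discs of radius $1/(8\sqrt n)$ about the $\lambda_i$ have total probability at most $\frac14$. The integral of the weighted sum over the rest of $|z|\le\frac14$ is $\lesssim\log n$. By Markov's inequality, $\|u\|\lesssim\kappa(S)\sqrt{\log n}$ with probability at least $\frac12$.

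Some $z$ satisfies both this bound and \eqref{ulow}. Therefore
\[
\kappa(S)\gtrsim\frac1{\delta\rho\sqrt{\log n}}\gtrsim\frac1{\log n}\min\Bigl(\frac{\sqrt n}\delta,\frac1{\delta^2}\Bigr),
\]
which proves the theorem. \hfill$\Box$

\subsection{Small perturbations}
The remaining part of \eqref{law} needs only the rank-$1$ variations of Section~\ref{sec:free}.

\begin{proposition}\label{prop:small}
For $0<\delta\le1$ we have $K(n,\delta)\le9\sqrt n/\delta$.
\end{proposition}

\begin{proof}
Let $\nu$ be normalized area on $|z|\le2$ and $\sigma=\delta/3$. Let $E$ maximize $\Phi(A+E)-\|E\|_F^2/\sigma^2$, and put $B=A+E$. Part (a) of the proof of Theorem~\ref{thm:free} gives $\|E\|\le\frac52\sigma<\delta$. As in \eqref{jensen}, for unit vectors $x,y$ and $t>0$,
\[
\int\log^+\bigl(t\,|y^*(z-B)^{-1}x|\bigr)\,d\nu(z)\le t^2/\sigma^2 .
\]
Let $t\to0$. A pole of order $k$ contributes an amount of order $t^{2/k}$, and a simple pole with residue $a$ contributes $(1+o(1))\,t^2|a|^2/8$. Hence $B$ is diagonalizable, and its spectral projectors satisfy $\sum_\lambda|y^*P_\lambda x|^2\le8/\sigma^2$.

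For $\|U\|_F=\|V\|_F=1$ it follows that $\sum_\lambda\|UP_\lambda V\|_F^2\le8/\sigma^2$. The ranks of the $P_\lambda$ sum to $n$, so $\sum_\lambda\|UP_\lambda V\|_1\le\sqrt{8n}/\sigma$. Apply \eqref{dil} and \eqref{cb} to $u(g)=\sum_\lambda g(\lambda)P_\lambda$. We obtain $S$ with $\kappa(S)\le9\sqrt n/\delta$ for which all $SP_\lambda S^{-1}$ are Hermitian. Then $SBS^{-1}$ is normal.
\end{proof}

\begin{remark}\rm
Davies \cite{Dav} measures the accuracy of approximate diagonalization at working precision $\eta$ by $\inf_E\bigl(\eta\,\kappa_V(A+E)+\|E\|\bigr)$. Apply \eqref{law} with $\delta=\min(n^{1/4}\eta^{1/2},\eta^{1/3})$. For $2^{-n}\le\eta\le1$, the worst-case accuracy over $\|A\|\le1$ is then
\[
\min\bigl(n^{1/4}\eta^{1/2},\,\eta^{1/3}\bigr)\,n^{o(1)} .
\]
In particular, a square-root law cannot hold with a constant independent of the dimension, while a cube-root law holds up to a subpolynomial factor.
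\end{remark}

\end{document}
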